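\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Esp}{\mathbf{E}}
\newcommand{\Cf}{\mathcal{C}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Fb}{\mathcal{F}_\beta}
\newcommand{\bF}{\overline{\mathcal{F}}_\beta}
\newcommand{\Pone}{\mathcal{P}_{\mathrm{inv},1}}
\newcommand{\Wo}{\mathbb{W}^{o}}
\newcommand{\Ws}{\mathbb{W}^{\star}}
\newcommand{\PN}{\mathbb{P}^{\beta}_N}
\newcommand{\sq}{\square}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hb}{\frac{\beta}{2}}
\newcommand{\ent}{\mathsf{ent}}
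\newcommand{\yy}{\mathsf{y}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title[The two-dimensional two-component plasma]{Large Deviations at All Scales and Uniqueness of the Equilibrium State for the Two-Dimensional Two-Component Plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional two-component plasma in its whole stability range $0<\beta<2$. We show that the free energy in the large deviation principle of Lebl\'e, Serfaty and Zeitouni is lower semi-continuous and has exactly one minimizer $P_\beta$, and that the rate function is the specific relative entropy with respect to $P_\beta$. We extend the large deviation principle to every mesoscopic window, down to the microscopic scale. We also prove that the microscopic point process converges to $P_\beta$ without any averaging, and that the remainder in the expansion of the free energy is exactly of order $\sqrt N$.
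\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
A signed configuration $\Cf$ is a pair of locally finite point configurations in $\R^2$, whose points $p$ carry the charges $q_p=+1$ and $q_p=-1$ respectively. It is simple if no two points coincide. The energy of a finite simple configuration is the sum over ordered pairs
\[
w(\Cf):=-\sum_{p\neq p'}q_pq_{p'}\log|p-p'|\quad\text{if }\sum_pq_p=0,\qquad w(\Cf):=+\infty\quad\text{otherwise.}
\]
The two-component plasma consists of $N$ positive charges $\vec X_N$ and $N$ negative charges $\vec Y_N$ in $\Lambda:=[0,1]^2$, distributed according to
\[
d\PN:=\frac1{Z_{N,\beta}}e^{-\hb w}\,d\vec X_N\,d\vec Y_N,\qquad Z_{N,\beta}:=\int_{\Lambda^{2N}}e^{-\hb w}\,d\vec X_N\,d\vec Y_N .
\]
This makes sense for $0<\beta<2$, which we assume throughout. For $\beta\geq2$ the integral diverges.

The thermodynamic limit of the free energy is due to Fr\"ohlich \cite{Fro} and to Gunson and Panta \cite{GP}. Lebl\'e, Serfaty and Zeitouni \cite{LSZ} described the system at the microscopic scale, by means of a large deviation principle (LDP) for the blown-up configuration averaged over the whole box. Their rate function is the lower semi-continuous envelope of a free energy. They left open whether this free energy is itself lower semi-continuous, and whether its minimizer is unique. Without uniqueness, the LDP does not imply that the microscopic process has a limit, even after averaging.

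We answer both questions affirmatively for all $\beta\in(0,2)$, and we remove the need for an average over the whole box.

\subsection{Main results}
We first recall the objects of \cite{LSZ}. Let $\Xc$ be the space of signed configurations, with the vague topology on each component. Put $\theta_x\Cf:=\Cf-x$ and $\sq_R:=(-R/2,R/2)^2$. The restriction to $\sq_R$ of a law $P$ on $\Xc$ is denoted by $P_R$. For stationary $P,P'$, the \emph{specific relative entropy} is
\[
\ent[P|P']:=\lim_{R\to\infty}R^{-2}\Ent(P_R|P'_R),
\]
if the limit exists in $[0,+\infty]$. It does when $P'$ is the law $\Pi$ of two independent Poisson processes of intensity $1$, and we write $\ent[P]:=\ent[P|\Pi]$. We let $n(P)$ be the mean number of points of both signs per unit area.

For a point $p$ of a simple configuration, let $r(p)$ be the minimum of $1$ and half the distance to the nearest other point. Let $\delta_p^{(r)}$ be the uniform probability measure on the circle of center $p$ and radius $r$, and put $\Cf_r:=\sum_pq_p\delta_p^{(r(p))}$. For a stationary law of simple configurations, set
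\[
\Wo(P):=\Esp_P\Big[\inf_{-\dv X=2\pi\Cf_r}\ \limsup_{R\to\infty}\frac1{R^2}\int_{\sq_R}|X|^2\Big],\qquad
\Ws(P):=\Esp_P\sum_{p\in\sq_1}|\log r(p)| .
\]
The free energy is\footnote{In the arXiv version of \cite{LSZ}, whose numbering we follow, the displayed definitions omit a factor $2$ in the attractive part of $w$ and the factor $1/2\pi$ in front of $\Wo$. We use the normalization dictated by the energy identity \cite[Lemma 2.3]{LSZ}, on which the proofs of that paper rest.}
\[
\Fb(P):=\hb\Big(\frac1{2\pi}\Wo(P)-\Ws(P)\Big)+\ent[P]
\]
if $\ent[P]<\infty$, and $+\infty$ otherwise.

Let $\Pone$ be the set of laws $\bar P=dx\otimes\bar P^x$ on $\Lambda\times\Xc$ such that a.e.\ $\bar P^x$ is stationary and the intensity of each sign has average $1$ over $\Lambda$. It carries the weak topology. Put $\bF(\bar P):=\int_\Lambda\Fb(\bar P^x)dx$ if $\int_\Lambda\ent[\bar P^x]dx<\infty$, and $+\infty$ otherwise. Finally, let $\Cf_N$ be a sample of $\PN$ dilated by $\sqrt N$, so that it lives in $\Lambda_N:=\sqrt N\Lambda$. The tagged empirical field is
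\[
\bar P_N:=\int_\Lambda\delta_{(x,\,\theta_{\sqrt Nx}\Cf_N)}\,dx .
\]

\begin{prop}[{\cite[Theorem 1]{LSZ}}]\label{prop:LSZ}
Let $\bF^{\rm sc}$ be the lower semi-continuous envelope of $\bF$ on $\Pone$. Then $\bar P_N$ satisfies an LDP at speed $N$, with good rate function $\bF^{\rm sc}-\inf\bF$ on $\Pone$ and $+\infty$ elsewhere.
\end{prop}

Our main result identifies this rate function and its zero set.

\begin{theo}\label{th:main}
For every $\beta\in(0,2)$ there exist a number $z=z_\beta>0$ and a stationary law $P_\beta$ on $\Xc$ with the following properties. The law $P_\beta$ is mixing, is invariant under isometries and under the exchange of signs, and has intensity $1$ for each sign. Moreover:
\begin{enumerate}
\item For every stationary $P$, the limit $\ent[P|P_\beta]$ exists. It is infinite if $\ent[P]=+\infty$, and otherwise
\[
\ent[P|P_\beta]=\Fb(P)-n(P)\log z-\hb .
\]
\item The map $P\mapsto\ent[P|P_\beta]$ is lower semi-continuous and vanishes only at $P_\beta$.
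\item The functional $\bF$ is lower semi-continuous on $\Pone$, and $dx\otimes P_\beta$ is its unique minimizer. The empirical field $\bar P_N$ satisfies an LDP at speed $N$ whose good rate function is, on $\Pone$,
\[
\bF(\bar P)-\min\bF=\int_\Lambda\ent[\bar P^x|P_\beta]\,dx .
\]
\end{enumerate}
\end{theo}

In particular $\bar P_N$ lies in any given neighborhood of $dx\otimes P_\beta$, except on an event of probability exponentially small in $N$. The same rate function governs all smaller scales.

\begin{theo}\label{th:local}
Let $B_N\subset\Lambda_N$ be axis-parallel squares of side $\ell_N$, where $\ell_N\to\infty$ and $\ell_N=o(\sqrt N)$. Then
\[
P_{B_N}:=\frac1{|B_N|}\int_{B_N}\delta_{\theta_x\Cf_N}\,dx
\]
satisfies an LDP at speed $\ell_N^2$. The good rate function is $\ent[P|P_\beta]$ if $P$ is stationary, and $+\infty$ otherwise.
\end{theo}

Here $\ell_N$ may diverge arbitrarily slowly, and $B_N$ may touch the wall. In a window of fixed size we obtain convergence with no averaging at all.

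\begin{theo}\label{th:conv}
Let $x_N\in\Lambda_N$ satisfy $\dist(x_N,\partial\Lambda_N)\to\infty$. On every bounded set, the law of $\theta_{x_N}\Cf_N$ converges to $P_\beta$ in total variation.
\end{theo}

The condition on $x_N$ is necessary, since there are no particles beyond the wall. Lastly, we find the true order of the error $o(N)$ in \cite[Corollary 1.3]{LSZ}.

\begin{theo}\label{th:Z}
There are $c,C>0$ depending only on $\beta$ such that, for $N$ large,
\[
-C\sqrt N\le\log Z_{N,\beta}-\hb N\log N+N\min\bF\le-c\sqrt N .
\]
\end{theo}

\subsection{Interpretation and method}
\paragraph{\textbf{Comparison with earlier work.}}
For short-range interactions, the link between large deviations and relative entropy is classical \cite{Geo}. For the one-component plasma, the LDP was proved in \cite{LS} and localized in \cite{Leb,AS}, and Boursier and Lebl\'e \cite{BL} recently obtained uniqueness of the minimizer for $0<\beta\le2$. For the two-component plasma, recent progress concerns the model with a cutoff beyond the collapse threshold; see \cite{BS} and the references there.

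Our tools come from ferromagnetism. Fr\"ohlich and Park \cite{FP} saw that Ginibre's inequality \cite{Gin} applies to charge-symmetric gases through the sine-Gordon transformation. They deduced that grand canonical correlation functions converge as the volume increases, and $P_\beta$ is a limit of this kind. See \cite{BW} for a recent use of these inequalities. For plane rotators, Messager, Miracle-Sol\'e and Pfister \cite{MMP} showed that aligned boundary conditions are extremal, and related uniqueness to the differentiability of the free energy, in the spirit of Lebowitz \cite{Lebo}; see also \cite{BFL}. Gielerak \cite{Gie} applied such ideas to the massive sine-Gordon model. Section \ref{sec:corr} adapts this method. The further work is to reach the singular, long-range, canonical model and the variational problem of \cite{LSZ}.

\smallskip
\paragraph{\textbf{Insulating and conducting walls.}}
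We trap the Laplace transform of the charge between its values for two gases in a large square, one with insulating walls and one with conducting walls. Their free energies differ by a perimeter term. By exact scaling, changing the side of the square amounts to changing the activity, so the two gases have nearly the same density. This is why no value of $\beta$ is exceptional. A Cauchy--Schwarz inequality then shows that close densities force close Laplace transforms.

To handle an arbitrary stationary process we need a screening construction, as in \cite{LS,LSZ}. Ours uses random thinning, which handles close dipoles at a cost of perimeter order in both energy and entropy. The idea of bracketing a Coulomb gas between two boundary conditions is also central in \cite{AS}.

We make no claim on the rate of mixing of $P_\beta$, nor on the existence of a coefficient of $\sqrt N$ in Theorem \ref{th:Z}.

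\smallskip
\paragraph{\textbf{Plan of the paper.}}
Section \ref{sec:prelim} contains the notation and the sine-Gordon representation, and Section \ref{sec:corr} the correlation inequalities. Section \ref{sec:walls} compares the two kinds of walls. Section \ref{sec:gibbs} constructs $P_\beta$ and proves Theorem \ref{th:conv}. Section \ref{sec:concl} deduces the other theorems from lower and upper bounds, which are proved in Sections \ref{sec:LB} and \ref{sec:UB}. Proposition \ref{prop:LSZ} is used only for the LDP in Theorem \ref{th:main}(3).

\section{Definitions, notation, and preliminary results}\label{sec:prelim}

\subsection{General notation}
We set $\alpha:=2-\beta/2\in(1,2)$. The letter $B$ denotes an open square, with $d_B(x):=\dist(x,\partial B)$, and $U$ denotes a bounded Borel set. We write $\Cf_U$ for the restriction of $\Cf$ to $U$, $|\Cf|$ for the number of points, and $\Cf(\psi):=\sum_pq_p\psi(p)$. Test functions are real. The Laplace transform $\psi\mapsto\Esp e^{\Cf(\psi)}$, $\psi\in C_c^\infty$, determines a law of simple configurations when it is finite.

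Let $\lambda_U$ be the measure on finite signed configurations given by
\[
\int F\,d\lambda_U:=\sum_{n\ge0}\frac1{n!}\sum_{q\in\{\pm1\}^n}\int_{U^n}F(x,q)\,dx .
\]
The restriction of $\Pi$ to $U$ is $\Pi_U=e^{-2|U|}\lambda_U$.

We use the standard properties of relative entropy \cite{DZ}. We have
\begin{equation}\label{entineq}
\Esp_PF\le\Ent(P|Q)+\log\Esp_Qe^F,
\end{equation}
and optimizing over bounded continuous $F$ recovers $\Ent(P|Q)$. Relative entropy is convex and lower semi-continuous, decreases under Markov kernels, and is superadditive when $Q$ is a product. In particular $\Ent(P_R|\Pi_R)\le R^2\ent[P]$.

\subsection{The gas in a box}
For an open set $O$ and a signed measure $\mu$ of bounded support, put
\[
D_O(\mu):=\sup_{V\in C_c^\infty(O)}\Big(2\int V\,d\mu-\frac1{2\pi}\int|\nabla V|^2\Big),\qquad D:=D_{\R^2}.
\]
Thus $D(\mu)=-\iint\log|x-y|\,d\mu\,d\mu$ if $\mu$ has total mass $0$, and $D(\mu)=+\infty$ otherwise. Also $D_B(\mu)=\iint G_B\,d\mu\,d\mu$, where $G_B(x,y)=-\log|x-y|+k_B(x,y)$ is the Dirichlet Green function. By definition,
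\begin{equation}\label{thomson}
D(\mu)\le\frac1{2\pi}\int|X|^2\qquad\text{whenever }-\dv X=2\pi\mu .
\end{equation}
The energy of a configuration in $B$ with conducting walls is
\[
w_B(\Cf):=\sum_{p\ne p'}q_pq_{p'}G_B(p,p')+\sum_pk_B(p,p).
\]
Suppose that the open disks of centers $p$ and radii $r_p$ are disjoint, and for the second identity that they lie in $B$. Newton's theorem gives
\begin{equation}\label{newton}
w(\Cf)=D\Big(\sum_pq_p\delta_p^{(r_p)}\Big)+\sum_p\log r_p,\qquad
w_B(\Cf)=D_B\Big(\sum_pq_p\delta_p^{(r_p)}\Big)+\sum_p\log r_p .
\end{equation}
For a configuration in $B$ we may take $r_p=r_B(p):=\min(r(p),d_B(p))$. Since $D_O$ is nonnegative and increases with $O$, we get
\begin{equation}\label{onsager}
w\ge w_B\ge\sum_p\log r_B(p),\qquad w_B(\Cf)\ge\sum_jw_{B_j}(\Cf_{B_j})\quad\text{if the squares $B_j$ tile $B$.}
\end{equation}
The next lemma is a version with walls of the stability bound of \cite{GP}.

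\begin{lem}\label{lem:stab}
Let $0<\gamma<1$ and $\zeta>0$. If $B$ has side $R\ge1$, then
\[
\int\zeta^{|\Cf|}\prod_pr_B(p)^{-\gamma}\,d\lambda_B\le e^{C(\gamma,\zeta)R^2}.
\]
\end{lem}

\begin{proof}
For labeled points $x_1,\dots,x_n$, put $d_i:=\min(1,d_B(x_i))$ and $s_i:=\min(1,\frac12\min_{j<i}|x_i-x_j|)$. Under a uniformly random labeling, a point is preceded by its nearest neighbor with probability at least $1/2$. Hence $\sum_p|\log r_B(p)|$ is at most the average over labelings of $\sum_i\big(|\log d_i|+2\log_+(d_i/s_i)\big)$. By Jensen's inequality,
\[
\int_{B^n}\prod_ir_B(x_i)^{-\gamma}\le\int_{B^n}\prod_i\big(d_i^{-\gamma}+s_i^{-2\gamma}\big).
\]
Integrate in the order $x_n,\dots,x_1$. For $t\le1$ the set $\{x_i:s_i<t\}$ has area at most $\min(R^2,4\pi nt^2)$, so each integration gives at most $CR^2(1+n/R^2)^\gamma$. It remains to sum $(CR^2)^n(1+n/R^2)^{\gamma n}/n!$. Since $\gamma<1$, this is at most $2^{-n}$ for $n\ge C'R^2$, and the other terms sum to at most $e^{C''R^2}$.
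\end{proof}

For an activity $z>0$, the \emph{insulating} and \emph{conducting} ensembles are the probability measures
\[
Q_U:=\frac1{\Xi_U}z^{|\Cf|}e^{-\hb w}\lambda_U,\qquad Q_B^c:=\frac1{\Xi^c_B}z^{|\Cf|}e^{-\hb w_B}\lambda_B .
\]
Both are symmetric under the exchange of signs, and $|\Cf|$ has all exponential moments. We denote by $\rho_U,\rho_B^c$ the one-point densities of positive charges, and by $\Lc_U,\Lc^c_B$ the Laplace transforms. A subscript $R$ stands for $\sq_R$. By dilation, $\Xi_R$ and $\Xi_R^c$ depend only on $zR^\alpha$. Therefore
\begin{equation}\label{scaling}
R\frac d{dR}\log\Xi_R=2\alpha\int\rho_R,\qquad R\frac d{dR}\log\Xi^c_R=2\alpha\int\rho^c_R .
\end{equation}

Lemma \ref{lem:stab} has two consequences for a stationary $P$ and $R\ge1$:
\begin{equation}\label{coercive}
n(P)+\Ws(P)\le C(1+\ent[P]),\qquad\Ent(P_R|\Pi_R)\le C\Ent(P_R|Q_R^c)+CR^2 .
\end{equation}
For the first, apply \eqref{entineq} in $B=\sq_5$ to $\frac12\sum_p(1+|\log r_B(p)|)$. For the second, fix $1<s<2/\beta$, with conjugate exponent $s'$. By \eqref{entineq} and H\"older's inequality, every bounded $F$ satisfies
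\[
\Esp_PF-\log\Esp_{\Pi_R}e^F\le s'\Ent(P_R|Q_R^c)+s'\log\|dQ_R^c/d\Pi_R\|_{L^s(\Pi_R)},
\]
and the last term is at most $CR^2$.

\subsection{Process level energy}
We need two facts about $\Wo$. In the first, $X$ is the truncated electric field $E_r$ of \cite{LSZ}.

\begin{lem}[{\cite[Lemmas 2.7 and 2.8]{LSZ}}]\label{lem:LSZ}
Consider stationary laws of simple configurations.
\begin{enumerate}
\item If $\Wo(P)<\infty$, there is a stationary random pair $(\Cf,X)$ such that $\Cf$ has law $P$, $-\dv X=2\pi\Cf_r$, and $\Esp\int_{\sq_1}|X|^2=\Wo(P)$.
\item The map $\Wo$ is lower semi-continuous.
\end{enumerate}
\end{lem}

\subsection{The sine-Gordon representation}
Let $\Phi$ be the Gaussian free field in the plane, with $\Var\Phi(\mu)=\beta D(\mu)$ for $\mu$ of total mass $0$. Its average on a circle surrounding all sets under consideration is taken independent and uniform on $[0,2\pi)$. Only $\Phi$ modulo $2\pi$ will matter. If $\mu$ is a finite combination of circle measures and smooth compactly supported densities, and has integer total mass, then
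\begin{equation}\label{char}
\EE e^{i\Phi(\mu)}=e^{-\hb D(\mu)} .
\end{equation}

We recall the Markov property \cite{She}. In disjoint squares $B_j$ we have $\Phi=\varphi_j+h_j$. The $\varphi_j$ are free fields of covariance $\beta G_{B_j}$, independent of each other and of the field outside the squares. The $h_j$ are harmonic and are determined by the field outside the squares. The same holds for a Dirichlet field in a larger square. For a continuous real function $h$ on $B$, we write $\EE_h$ for the expectation when $\Phi=\varphi+h$ in $B$ and $\varphi$ has covariance $\beta G_B$.

For $g$ real, bounded and of bounded support, and for $\psi\in C_c^\infty$, define
\begin{gather*}
M(g):=\lim_{\ep\to0}\ep^{-\beta/2}\int g(x)e^{i\Phi(\delta_x^{(\ep)})}dx,\qquad A(U):=2\re M(\one_U),\\
f_\psi:=\frac{\Delta\psi}{2\pi\beta},\qquad Y_\psi:=\exp\Big(\frac1{4\pi\beta}\int|\nabla\psi|^2+i\Phi(f_\psi)\Big).
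\end{gather*}
Under $\EE_h$ we integrate over $\{d_B>\ep\}$ and read $\Phi(\delta_x^{(\ep)})$ as $\varphi(\delta_x^{(\ep)})+h(x)$. The variable $Y_\psi$ has constant modulus, $Y_{-\psi}=\overline{Y_\psi}$, and $Y_{\psi+\psi'}=Y_\psi Y_{\psi'}$ for disjoint supports. The variable $M$ is the imaginary chaos of \cite{LRV,JSW}, and the following representation is classical \cite{Fro}.

\begin{lem}\label{lem:SG}
The limit $M(g)$ exists in every $L^p$, $p<\infty$, and all exponential moments are bounded uniformly in $\ep$. Let $\omega$ be a finite configuration, possibly empty. Let $\omega^\eta:=\sum_{p\in\omega}q_p\delta_p^{(\eta)}$, where the disks of radius $\eta$ are disjoint and avoid $U\cup\supp\psi$. Then
\begin{equation}\label{SG1}
\eta^{-\hb|\omega|}\,\EE\big[Y_\psi e^{i\Phi(\omega^\eta)}e^{zA(U)}\big]=\int e^{\Cf(\psi)}z^{|\Cf|}e^{-\hb w(\Cf\cup\omega)}d\lambda_U(\Cf).
\end{equation}
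If $U\cup\supp\psi\subset B$, and if $h$ is harmonic or $\psi=0$, then
\begin{equation}\label{SG2}
\EE_h\big[Y_\psi e^{zA(U)}\big]=\int e^{\Cf(\psi)+i\Cf(h)}z^{|\Cf|}e^{-\hb w_B(\Cf)}d\lambda_U(\Cf).
\end{equation}
For $g$ supported in $U$, an extra factor $zM(g)$ (resp.\ $z\overline{M(g)}$) on the left inserts on the right the sum of $g$ over the positive (resp.\ negative) points of $\Cf$.
\end{lem}

\begin{proof}
At fixed $\ep$, expand the exponential and integrate out the field, using $\beta G_Bf_\psi=-\psi$. By \eqref{newton} the integrands converge for distinct points.

To dominate them, replace the radius $\ep$ at each point by $\max(\ep,r_B(p))$. A disk that has been enlarged meets no other disk, so mutual energies do not change. Hence
\[
D_B\Big(\sum_pq_p\delta_p^{(\ep)}\Big)+|\Cf|\log\ep\ge\sum_p\log r_B(p).
\]
In the plane we use $D\ge D_B$ for a large $B$. The integrands are therefore at most $C^{1+|\Cf|}\prod_pr_B(p)^{-\beta/2}$, and Lemma \ref{lem:stab} applies. This gives the moment bounds and the limits of the expectations. Convergence in $L^2$ follows by computing the second moment with two values of $\ep$. By superharmonicity, its integrand is dominated by the Boltzmann weight of a point dipole.
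\end{proof}

In particular $\Xi_U=\EE e^{zA(U)}$, $\Xi_B^c=\EE_0e^{zA(B)}$, and
\begin{equation}\label{hle0}
\EE_he^{zA(U)}\le\EE_0e^{zA(U)}\qquad(U\subset B).
\end{equation}
We write $\langle\cdot\rangle_U$ for $\EE$ tilted by $e^{zA(U)}$, and $\langle\cdot\rangle_h$ for $\EE_h$ tilted by $e^{zA(B)}$. Both are expectations under probability measures.

Let $W$ be measurable with respect to the field outside $B$, and let $h$ be the harmonic part of $\Phi$ in $B$. For a configuration in $B$ and $\eta$ small, put
\begin{equation}\label{defT}
T_W(\Cf):=\eta^{-\hb|\Cf|}\EE\big[e^{i\Phi(\Cf^\eta)}W\big]=e^{-\hb w_B(\Cf)}\,\EE\big[e^{i\Cf(h)}W\big].
\end{equation}
By \eqref{SG1}, if $W=A(U\setminus B)^k/k!$, then $T_W(\Cf)$ is the integral of $e^{-\hb w(\Cf\cup\omega)}$ over the configurations $\omega$ of $k$ points in $U\setminus B$.

\section{Correlation inequalities}\label{sec:corr}

\subsection{Insulating walls}
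Let $\Kc$ be the convex cone generated by the variables $\cos\Phi(\mu)$, with $\mu$ as in \eqref{char}, closed under convergence in all $L^p$, $p<\infty$. It is stable under products. It contains $\re Y_\psi$, $A(U)$, $e^{zA(U)}$, and $\re M(g)$ for $g\ge0$. Its elements are even functions of $\Phi$.

The inequalities of this section all rest on Ginibre's observation \cite{Gin}. Let $u,v$ be i.i.d.\ fields, let $u_x,v_x$ be their averages on the circle of radius $\ep$ around $x$, and let $\kappa>0$. Then
\begin{equation}\label{form}
[F,F']:=\EE\Big[F(u)F'(v)\exp\Big(\kappa\int_U\cos u_x\cos v_x\,dx\Big)\Big]
\end{equation}
is a symmetric positive semi-definite form on bounded real functions. Indeed
\[
[F,F]=\sum_n\frac{\kappa^n}{n!}\int_{U^n}\Big(\EE\Big[F(u)\prod_{i=1}^n\cos u_{x_i}\Big]\Big)^2dx .
\]

\begin{lem}[\cite{Gin,FP}]\label{lem:Gin}
For $W,W'\in\Kc$ and any $U$, possibly empty, $\langle WW'\rangle_U\ge\langle W\rangle_U\langle W'\rangle_U$.
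\end{lem}

\begin{proof}
It suffices to take $W=\cos\Phi(\mu)$, $W'=\cos\Phi(\mu')$ and $\ep>0$. Two independent copies of the field modulo $2\pi$ can be written as $\Phi=u-v$ and $\Phi'=u+v$, where $u,v$ are i.i.d.\ free fields with half the variance and with uniform additive constants. The product of the two weights is the weight in \eqref{form} with $\kappa=4z\ep^{-\beta/2}$. Since $\cos\Phi(\mu)-\cos\Phi'(\mu)=2\sin u(\mu)\sin v(\mu)$, the covariance is a positive multiple of $[F,F]$ with $F=\sin u(\mu)\sin u(\mu')$.
\end{proof}

\begin{coro}\label{cor:Gin}
\begin{enumerate}
\item For disjoint $U,V,V'$ we have $\Xi_{U\cup V\cup V'}\,\Xi_U\ge\Xi_{U\cup V}\,\Xi_{U\cup V'}$.
\item If $\supp\psi\subset B\subset U$, then $\Esp_{Q_U}[\cosh\Cf(\psi)\,|\,\Cf_{U\setminus B}]\ge\Lc_B(\psi)$ almost surely.
\item If $W\in\Kc$ is measurable with respect to the field outside $B$, then $T_W\ge e^{-\hb w}\,\EE W$.
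\end{enumerate}
\end{coro}

\begin{proof}
For (1), take $W=e^{zA(V)}$ and $W'=e^{zA(V')}$. By \eqref{SG1}, the conditional expectation in (2), given $\Cf_{U\setminus B}=\omega$, equals $\langle\re Y_\psi\cos\Phi(\omega^\eta)\rangle_B/\langle\cos\Phi(\omega^\eta)\rangle_B$. For (3), take $U=\emptyset$ and $W'=\cos\Phi(\Cf^\eta)$.
\end{proof}

\subsection{Conducting walls}
For $h$ harmonic in $B$ and $\psi,g$ supported in $B$, put
\[
\yy_h(\psi):=\langle Y_\psi\rangle_h,\qquad\mm_h(\psi,g):=z\langle Y_\psi M(g)\rangle_h,\qquad\dd_h(\psi,g):=\mm_0(\psi,|g|)-\re\mm_h(\psi,|g|).
\]
The numbers $\yy_0,\mm_0$ are real. We have $\yy_0(\psi)=\Lc_B^c(\psi)$ and $\mm_0(0,g)=\int g\rho_B^c$.

\begin{lem}\label{lem:MMP}
We have $|\yy_h(\psi)|\le\yy_0(\psi)$, and $|\mm_h(\psi,g)|\le\mm_0(\psi,g)$ for $g\ge0$. Moreover, for $g$ of any sign,
\begin{equation}\label{CS}
\big(\mm_0(\psi,g)\re\yy_h(\psi)-\yy_0(\psi)\re\mm_h(\psi,g)\big)^2\le\dd_h(0,g)\,\dd_h(2\psi,g).
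\end{equation}
\end{lem}

\begin{proof}
We work at fixed $\ep$ and let $\ep\to0$ at the end. Let $\Phi=\varphi$ and $\Phi'=\varphi'+h$ be independent. Then $u:=(\Phi'+\Phi)/2$ and $v:=(\Phi'-\Phi)/2$ are i.i.d., and the product of the weights is again that of \eqref{form}. Normalize the form so that $[1,1]=1$. For any $\mu$ and any $\vartheta\in\R$,
\[
\langle\cos\Phi(\mu)\rangle_0-\langle\cos(\Phi(\mu)+\vartheta)\rangle_h=2[F,F]\ge0,\qquad F:=\sin(u(\mu)+\vartheta/2).
\]
Taking $\mu=f_\psi$ and optimizing in $\vartheta$ gives the first bound. Taking $\mu=f_\psi+\delta_x^{(\ep)}$, integrating against $g$ and optimizing in $\vartheta$ gives the second.

Now write $f=f_\psi$, $\delta=\delta_x^{(\ep)}$ and $c_h(\mu):=\langle\cos\Phi(\mu)\rangle_h$. We have
\[
2\sin u(\delta)\sin v(\delta+2f)=\cos\big(\Phi(\delta+f)-\Phi'(f)\big)-\cos\big(\Phi'(\delta+f)-\Phi(f)\big).
\]
Sines have mean zero under $\langle\cdot\rangle_0$. The Cauchy--Schwarz inequality for \eqref{form} therefore gives
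\[
\big(c_0(\delta+f)c_h(f)-c_0(f)c_h(\delta+f)\big)^2\le(c_0-c_h)(\delta)\cdot(c_0-c_h)(\delta+2f).
\]
Take square roots, integrate against $z\ep^{-\beta/2}|g(x)|\,dx$, and apply Cauchy--Schwarz in $x$. Since $|Y_\psi|^4=|Y_{2\psi}|$, we obtain \eqref{CS}.
\end{proof}

By the Markov property, if $U\supset B$, then $\langle\cdot\rangle_U$ restricted to observables in $B$ is a mixture of the $\langle\cdot\rangle_h$. So is $\langle\cdot\rangle_0$ in a larger square $B'\supset B$. Hence Lemmas \ref{lem:Gin} and \ref{lem:MMP} give, a.e.\ on $B$ and for $\supp\psi\subset B$,
\begin{equation}\label{mono}
\rho_B\le\rho_U\le\rho_B^c,\quad\rho^c_{B'}\le\rho^c_B,\qquad\Lc_B(\psi)\le\Lc_U(\psi)\le\Lc_B^c(\psi),\quad\Lc^c_{B'}(\psi)\le\Lc_B^c(\psi).
\end{equation}
Likewise, for disjoint squares $B_j\subset U$ and $\supp\psi_j\subset B_j$,
\begin{equation}\label{product}
\Esp_{Q_U}\prod_je^{\Cf(\psi_j)}=\Big\langle\prod_j\yy_{h_j}(\psi_j)\Big\rangle_U\le\prod_j\Lc^c_{B_j}(\psi_j).
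\end{equation}

The next estimate says that the density controls all other observables.

\begin{prop}\label{prop:key}
Fix $\psi$ and a square $B_0\supset\supp\psi$. There is $C_\psi$ such that, for every square $B\supset B_0$,
\[
\Lc_B^c(\psi)-\Lc_B(\psi)\le C_\psi\Big(\int|\psi|\,(\rho_B^c-\rho_B)\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
Let $F_h(s):=\re\yy_h(s\psi)$. This function is even, and $F_h(0)=1$. Differentiating \eqref{SG2} and using the last assertion of Lemma \ref{lem:SG}, we get
\[
F_h'(s)=z\re\big\langle Y_{s\psi}\big(M(\psi)-\overline{M(\psi)}\big)\big\rangle_h=\re\mm_h(s\psi,\psi)-\re\mm_h(-s\psi,\psi).
\]
So \eqref{CS} yields
\[
|F_0F_h'-F_0'F_h|(s)\le\sum_\pm\big(\dd_h(0,\psi)\,\dd_h(\pm2s\psi,\psi)\big)^{1/2}.
\]
We have $\dd_h(\pm2s\psi,\psi)\le2\mm_0(\pm2s\psi,|\psi|)$. By the mixture argument above, this is at most its value in the square $B_0$, which is bounded for $s\in[0,1]$. Also $F_0(s)=\Esp_{Q_B^c}\cosh(s\Cf(\psi))$ lies in $[1,|Y_\psi|]$. Integrating $(F_h/F_0)'$ over $[0,1]$ gives
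\[
F_0(1)-F_h(1)\le C_\psi\,\dd_h(0,\psi)^{1/2}.
\]
Average over the law of $h$ under $\langle\cdot\rangle_B$ and use Jensen's inequality.
\end{proof}

\section{Comparison of the two ensembles}\label{sec:walls}

\subsection{Bounds on the partition functions}

\begin{lem}\label{lem:perim}
For every $z>0$ there is $C$ such that $0\le\log\Xi^c_R-\log\Xi_R\le CR$ for $R\ge1$.
\end{lem}

\begin{proof}
The first inequality follows from \eqref{onsager}. For the second we may assume $R\ge4$. Let $B=\sq_R$ and $Z(h):=\EE_he^{zA(B)}$, so that $\Xi_R=\EE Z(h)$.

\emph{Step 1: a lower bound on $Z(h)$.} Put $\chi:=\min(1,(2d_B-1)_+)$ and $S:=\{x\in B:\frac12\le d_B(x)\le1\}$. Shift $\varphi$ by $-\chi h$ with the Cameron--Martin formula, and apply Jensen's inequality under $\langle\cdot\rangle_0$. The terms that are odd in $\varphi$ have mean zero, so
\[
\log\frac{Z(h)}{\Xi_R^c}\ge-2\int_B\rho_B^c\,\big(1-\cos((1-\chi)h)\big)-\frac1{4\pi\beta}\int|\nabla(\chi h)|^2 .
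\]
The first integrand is supported in $\{d_B\le1\}$. This set is covered by $O(R)$ unit squares contained in $B$, so the first integral is $O(R)$ by \eqref{mono}. Since $h$ is harmonic, $\int|\nabla(\chi h)|^2=\int h^2|\nabla\chi|^2\le4\int_Sh^2$.

\emph{Step 2: averaging over $h$.} Cut $S$ into $n=O(R)$ cells $S_l$ of diameter at most $2$, consecutive cells being adjacent, and choose $x_l\in S_l$. Since $Z(h+2\pi)=Z(h)$, we may assume $|h(x_1)|\le\pi$. With $a_l:=h(x_l)-h(x_1)$, Step 1 gives, for some constant $K$,
\[
\Xi_R\ge e^{-CR}\,\Xi_R^c\ \EE\exp\Big(-K\sum_la_l^2-K\sum_l\int_{S_l}(h-h(x_l))^2\Big).
\]
The increments of $h$ are centered Gaussian. For $x,y\in S$ with $|x-y|\le4$,
\[
\Var(h(x)-h(y))\le\beta D(\delta_x^{(1/4)}-\delta_y^{(1/4)})\le C .
\]
Now $\EE e^{-K\sum a_l^2}=(\det\Sigma)^{-1/2}$, where $\Sigma$ is the covariance matrix of $b_l:=\sqrt{2K}a_l+\xi_l$ and the $\xi_l$ are independent standard Gaussians. Passing to increments and using Hadamard's inequality, $\det\Sigma\le\Var(b_1)\prod_l\Var(b_{l+1}-b_l)\le C^n$. Tilting a Gaussian law by $e^{-K\sum a_l^2}$ decreases all variances. By Jensen's inequality under the tilted law, the second sum therefore costs at most a further factor $e^{-CR}$.
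\end{proof}

By Corollary \ref{cor:Gin}(1), $U\mapsto\log\Xi_U$ is nonnegative and superadditive. Hence $p(z):=\lim R^{-2}\log\Xi_R$ exists, it is positive, and $\log\Xi_U\le p(z)|U|$ for every rectangle $U$. The Markov property and \eqref{hle0} give $\Xi_{kR}\le(\Xi_R^c)^{k^2}$, so $p(z)R^2\le\log\Xi_R^c$. By scaling, $p(z)=p(1)z^{2/\alpha}$.

\emph{From now on, $z=z_\beta$ is the solution of $p(z)=\alpha$.} Thus, for $R\ge1$,
\begin{equation}\label{pressure}
\alpha R^2-CR\le\log\Xi_R\le\alpha R^2\le\log\Xi_R^c\le\alpha R^2+CR .
\end{equation}

\begin{lem}\label{lem:strict}
There is $c>0$ such that $\log\Xi_R\le\alpha R^2-cR$ for $R$ large.
\end{lem}

\begin{proof}
Let $H(a):=\log\Xi_{[0,a]\times[0,R]}\le\alpha aR$. By Corollary \ref{cor:Gin}(1), $H(a+b)-H(a)$ is nondecreasing in $a$, so it is at most $\alpha bR$. Hence $H(R)\le H(\ep)+\alpha(R-\ep)R$. It suffices to find $\ep>0$ with $H(\ep)\le\alpha\ep R/2$ for large $R$.

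Let $B=\sq_L$, let $I\subset B$ be its middle vertical strip of width $\ep\le1$, and let $X:=zA(I)$. Stack $\lceil R/L\rceil$ copies of $B$ and use \eqref{hle0}. For $R\ge L$ this gives
\[
H(\ep)\le\frac{2R}L\log\EE_0e^X\le\frac{2R}L\big(\EE_0X+\EE_0[X^2e^{|X|}]\big).
\]
Since $k_B(x,x)\ge\log d_B(x)$, we have $\EE_0X\le C\ep L^{1-\beta/2}$. For a configuration of two points $x,y$, \eqref{onsager} gives
\[
e^{-\hb w_B}\le C_L\big(|x-y|^{-\beta}+(d_B(x)d_B(y))^{-\beta/2}\big).
\]
Indeed, if one of the distances to the wall is less than $|x-y|/2$, both are less than $3|x-y|/2$. Using $|x-y|^{-\beta}\le|x_1-y_1|^{-\beta/2}|x_2-y_2|^{-\beta/2}$, we find $\EE_0X^2\le C_L\ep^\alpha$. As $\alpha>1$ and the exponential moments of $X$ are bounded uniformly in $\ep$, H\"older's inequality gives $\EE_0[X^2e^{|X|}]=o(\ep)$. Choose $L$ large and then $\ep$ small.
\end{proof}

\begin{prop}\label{prop:Z}
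For $N$ large, $\log Z_{N,\beta}-\hb N\log N+(2\log z+\hb)N\in[-C\sqrt N,-c\sqrt N]$.
\end{prop}

\begin{proof}
The configurations with $2k$ points contribute $z^{2k}t^{\alpha k}Z_{k,\beta}/(k!)^2$ to $\Xi_{\sqrt t}$. Define $e_k$ by
\begin{equation}\label{ek}
z^{2k}Z_{k,\beta}/(k!)^2=k^{-\alpha k}e^{\alpha k+e_k},\qquad e_0=0 .
\end{equation}
By Stirling's formula, the quantity to be estimated is $e_N+O(\log N)$. With $I(k):=k\log(k/N)-k+N$, we have
\[
e^{-\alpha N}\,\Xi_{\sqrt N}=\sum_{k\ge0}e^{e_k-\alpha I(k)} .
\]
The term $k=N$ shows that $e_N\le0$ for all $N$, and that $e_N\le-c\sqrt N$ for large $N$.

By \eqref{pressure}, the sum is at least $e^{-C\sqrt N}$. For $K$ large, the terms with $|k-N|>KN^{3/4}$ contribute less than half of this. So $e_k\ge-C'\sqrt N$ for some $k$ with $|k-N|\le KN^{3/4}$. Now $Z_{k,\beta}=\EE|M(\one_\Lambda)|^{2k}$ is log-convex in $k$, and $e_k-\log Z_{k,\beta}$ extends to a smooth function of $k$ with second derivative $O(1/k)$. Therefore
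\[
2e_k\le e_N+e_{2k-N}+C(k-N)^2/N\le e_N+CK^2\sqrt N ,
\]
which is the lower bound.
\end{proof}

\subsection{The walls are not felt in the bulk}

\begin{prop}\label{prop:gap}
For every $\psi\in C_c^\infty$, we have $\Lc_R^c(\psi)-\Lc_R(\psi)=O(R^{-1/2})$ as $R\to\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:perim}, the mean value theorem and \eqref{scaling}, there is $R'\in[R,2R]$ such that $\int(\rho_{R'}^c-\rho_{R'})\le CR$. Suppose that $\supp\psi\subset\sq_{R/2}$. For $y\in\sq_{R/2}$ we have $\supp\psi\subset\sq_{R'}-y\subset\sq_{3R}$. So \eqref{mono} gives
\[
\int|\psi|\,(\rho^c_{3R}-\rho_{3R})\le\int|\psi(x)|\,(\rho^c_{R'}-\rho_{R'})(x+y)\,dx .
\]
The average of the right-hand side over $y$ is at most $C\|\psi\|_1/R$. Apply Proposition \ref{prop:key}.
\end{proof}

By \eqref{mono}, $\Lc_B(\psi)$ and $\Lc_B^c(\psi)$ therefore have a common limit $\Lc(\psi)$ as $B$ increases to $\R^2$. Since \eqref{mono} holds for squares of any position and orientation, $\Lc$ is invariant under isometries. It is also even.

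\section{Study of the Gibbs measure}\label{sec:gibbs}

\subsection{The limit process}
Call $W$ \emph{admissible} for $B$ if $W\in\Kc$, $W\ge0$, $\EE W=1$, and $W$ is measurable with respect to the field outside $B$. Put $J^W:=z^{|\Cf|}T_W$. By Corollary \ref{cor:Gin}(3) and \eqref{defT},
\begin{equation}\label{JW}
z^{|\Cf|}e^{-\hb w}\le J^W\le z^{|\Cf|}e^{-\hb w_B}.
\end{equation}
Let $Q^W$ be the probability measure proportional to $J^W\lambda_B$. For $U\supset B$, the restriction of $Q_U$ to $B$ is $Q^W$ with $W$ proportional to $e^{zA(U\setminus B)}$.

\begin{lem}\label{lem:adm}
Fix $B$. For $W$ admissible and $\supp\psi\subset B$,
\[
\Lc_B(\psi)\le\Esp_{Q^W}e^{\Cf(\psi)}\le\Lc_B^c(\psi).
\]
The family of all such $Q^W$ is relatively compact in total variation.
\end{lem}

\begin{proof}
By \eqref{SG2}, $\Esp_{Q^W}e^{\Cf(\psi)}=\langle W\re Y_\psi\rangle_B/\langle W\rangle_B$. Since $W\in\Kc$, Lemma \ref{lem:Gin} gives the lower bound. Since $W\ge0$, the ratio is an average of $\re\yy_h(\psi)$, and Lemma \ref{lem:MMP} gives the upper bound.

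Let $x,y\in\{d_B>\eta\}$ and $\mu:=\delta_x^{(\eta)}-\delta_y^{(\eta)}$. By Lemma \ref{lem:Gin} with $U=\emptyset$,
\[
e^{-\hb D_B(\mu)}\,\EE[W\cos(h(x)-h(y))]=\EE[W\cos\Phi(\mu)]\ge e^{-\hb D(\mu)} .
\]
Hence $\EE[W|e^{ih(x)}-e^{ih(y)}|^2]\le\beta D(\mu)$, which tends to $0$ with $|x-y|$ at fixed $\eta$. So, for a fixed number of points, the functions $\Cf\mapsto\EE[We^{i\Cf(h)}]$ are bounded and locally equicontinuous. The Arzel\`a--Ascoli theorem and the domination \eqref{JW} show that the $J^W$ are relatively compact in $L^1(\lambda_B)$. Their integrals are at least $J^W(\emptyset)=1$.
\end{proof}

\begin{prop}\label{prop:Pbeta}
As $L\to\infty$, $Q_L$ converges in total variation on bounded sets to a law $P_\beta$ with Laplace transform $\Lc$. This law is invariant under isometries and the exchange of signs, is mixing, and has intensity $1$ for each sign. For $R\ge1$,
\begin{equation}\label{sandwich}
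e^{-CR}Q_R\le(P_\beta)_R\le e^{CR}Q_R^c .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{JW} and \eqref{pressure}, every $Q^W$ in $\sq_R$ satisfies \eqref{sandwich}. In particular the exponential moments of the number of points in $\sq_R$ are uniformly bounded. By Lemma \ref{lem:adm}, limit points exist. They are simple and have Laplace transform $\Lc$. This proves the convergence, the invariances and \eqref{sandwich}.

Let $\rho$ be the intensity of each sign. By \eqref{mono}, $\rho_R\le\rho\le\rho_R^c$ on $\sq_R$. Integrating \eqref{scaling} gives $\log\Xi_R-C\le\alpha\rho R^2\le\log\Xi_R^c+C$, so $\rho=1$.

Let $\psi,\psi'\in C_c^\infty(\sq_R)$ and $\psi'_y:=\psi'(\cdot-y)$. For $|y|$ large, \eqref{product} shows that each of the four numbers $\Esp_{P_\beta}e^{\pm\Cf(\psi)\pm\Cf(\psi'_y)}$ is at most $\Lc_R^c(\psi)\Lc_R^c(\psi')$. Their mean is $\Esp_{P_\beta}[\cosh\Cf(\psi)\cosh\Cf(\psi'_y)]$, which is at least $\Lc_R(\psi)\Lc_R(\psi')$ by Corollary \ref{cor:Gin}(2). Since $R$ is arbitrary, all four tend to $\Lc(\psi)\Lc(\psi')$ as $|y|\to\infty$. Applying this to multiples of $\psi$ and $\psi'$, we see that $\Cf(\psi)$ and $\Cf(\psi'_y)$ are asymptotically independent. The functions $e^{i\Cf(\psi)}$ span a dense subspace of $L^2(P_\beta)$, so $P_\beta$ is mixing.
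\end{proof}

\subsection{Local equivalence of ensembles}
Let $B=B_N\subset\Lambda_N$ be any squares with $|B|=o(N)$. Put
\[
\xi:=\frac z{2N}A(\Lambda_N\setminus B),\qquad\kappa_n:=\frac{\EE|\xi|^{2N-n}}{\EE\,\xi^{2N}} .
\]
By the remark after \eqref{defT}, the law of $(\Cf_N)_B$ is proportional to $J_N\lambda_B$, where
\begin{equation}\label{JN}
J_N(\Cf):=z^n\prod_{j=0}^{n-1}\Big(1-\frac j{2N}\Big)\cdot\frac{T_{\xi^{2N-n}}(\Cf)}{\EE\,\xi^{2N}}\qquad\text{for }n=|\Cf|\le2N,
\end{equation}
and $J_N:=0$ for $n>2N$. Note that $J_N(\emptyset)=1$.

\begin{lem}\label{lem:kappa}
For $N$ large, $\kappa_n\le C^n$ for $0\le n\le2N$. For any sequence $n_N=o(N)$, we have $|\log\kappa_n|\le o(1)|n|$ uniformly in $|n|\le n_N$.
\end{lem}

\begin{proof}
By \eqref{SG1} and \eqref{ek}, $\EE(zA(\Lambda_N))^{2k}=(2k)!\,(N/k)^{\alpha k}e^{\alpha k+o(k)}$. Since $1-\alpha/2=\beta/4$, it follows that
\[
\Big\|\frac z{2N}A(\Lambda_N)\Big\|_{L^{2k}}\to(t/e)^{\beta/4}\qquad\text{when }k/N\to t>0 .
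\]
For every $K>0$, Lemma \ref{lem:stab} gives $\EE e^{K|A(B)|}\le2e^{C(K)(1+|B|)}=e^{o(N)}$. Hence $\|A(B)\|_{L^{2k}}\le(2k/K)e^{o(1)}$, and so $\|A(B)\|_{L^{2k}}=o(N)$. By Minkowski's inequality and the monotonicity of $L^p$ norms,
\[
\Psi_N(t):=\frac1{2N}\log\EE|\xi|^{2Nt}\longrightarrow\frac\beta4\,t(\log t-1)\qquad(t>0).
\]
The $\Psi_N$ are convex, and their limit has derivative $0$ at $t=1$. Their difference quotients in a shrinking neighborhood of $1$ therefore tend to $0$ uniformly. As $\log\kappa_n=2N(\Psi_N(1-\frac n{2N})-\Psi_N(1))$, this is the second claim. The first follows from $\kappa_n\le\|\xi\|_{L^{2N}}^{-n}$.
\end{proof}

In particular,
\begin{equation}\label{dom}
J_N\le C^{|\Cf|}e^{-\hb w_B}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:conv}]
Translate so that $x_N=0$, and fix a square $B$. It lies in the box for $N$ large. Let $\EE_N$ be $\EE$ tilted by $\xi^{2N}$, and let $s$ be the sign of $\xi$. By Lemma \ref{lem:kappa}, $\EE_N|\xi|^n\to1$ for every fixed integer $n$, of either sign. Expanding the square, $\EE_N(|\xi|^n-1)^2\to0$. Hence
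\[
\EE_N|\xi^{-n}-s^n|\to0,\qquad\EE_N\big|\tfrac12(1+\xi)^2-(1+s)\big|\to0 .
\]
The shift $\Phi\mapsto\Phi+\pi$ preserves $\EE_N$ and reverses $s$. It multiplies $e^{i\Cf(h)}$ by $(-1)^n$, where $n=|\Cf|$. Therefore
\[
\EE_N[e^{i\Cf(h)}s^n]=\EE_N[e^{i\Cf(h)}(1+s)].
\]
The weight $W_N$ proportional to $\xi^{2N}(1+\xi)^2$ is admissible, because it is a square and a polynomial in $\xi$ with nonnegative coefficients. The last two displays and \eqref{JN} show that $J_N-J^{W_N}\to0$ pointwise. By \eqref{JW} and \eqref{dom}, this also holds in $L^1(e^{K|\Cf|}\lambda_B)$ for every $K$.

By Lemma \ref{lem:adm}, the laws of $(\Cf_N)_B$ are thus relatively compact in total variation. For $\supp\psi\subset B$, the limit points of $\Esp e^{\Cf_N(\psi)}$ lie in $[\Lc_B(\psi),\Lc_B^c(\psi)]$. Since $B$ is arbitrary, $\Esp e^{\Cf_N(\psi)}\to\Lc(\psi)$. With \eqref{dom}, this identifies every limit point as the restriction of $P_\beta$.
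\end{proof}

For large deviations we need a cruder comparison, valid in growing squares.

\begin{lem}\label{lem:comp}
Let $B=B_N\subset\Lambda_N$ have side $\ell\to\infty$, with $\ell^2=o(N)$, and let $E_\tau:=\{|\Cf_B|\le\tau\ell^2\}$. There is $\tau_0=\tau_0(\beta)$ such that, for $\tau\ge\tau_0$ and $N$ large, $\PN(E_\tau^c)\le e^{-(\tau-\tau_0)\ell^2}$. On $E_\tau$, the law of $(\Cf_N)_B$ lies between
\[
e^{-o(\ell^2)}Q_B\qquad\text{and}\qquad e^{-\alpha\ell^2+o(\ell^2)}z^{|\Cf|}e^{-\hb w_B}\lambda_B .
\]
\end{lem}

\begin{proof}
By \eqref{dom}, Lemma \ref{lem:stab} and Markov's inequality, both $J_N$ and $z^{|\Cf|}e^{-\hb w}$ have integral at most $e^{-(\tau-\tau_0)\ell^2}$ over $E_\tau^c$. Since $\int J_N\,d\lambda_B\ge1$, the first claim follows. On $E_\tau$, \eqref{JN} and Lemma \ref{lem:kappa} give
\[
e^{-o(\ell^2)}z^{|\Cf|}e^{-\hb w}\le J_N\le e^{o(\ell^2)}z^{|\Cf|}e^{-\hb w_B}.
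\]
The lower bound uses Corollary \ref{cor:Gin}(3); only neutral configurations matter there, and for them $n$ is even. By \eqref{pressure} it follows that $\int J_N\,d\lambda_B=e^{\alpha\ell^2+o(\ell^2)}$.
\end{proof}

\section{The rate function and main conclusions}\label{sec:concl}

For a stationary $P$, define
\[
\Gc(P):=\Fb(P)-n(P)\log z-\hb\quad\text{if }\ent[P]<\infty,\qquad\Gc(P):=+\infty\quad\text{otherwise}.
\]
By \eqref{coercive}, $\Gc(P)>-\infty$. For $R\ge1$, define
\[
\Gc_R(P):=R^{-2}\big(\Ent(P_R|Q_R^c)-\log\Xi_R^c+\alpha R^2\big)=R^{-2}\Ent(P_R|Q_R^c)+O(1/R).
\]
The theorems follow from the four propositions below. The first two are proved in Section \ref{sec:LB} and the last two in Section \ref{sec:UB}. We denote by $\mathcal B(P,\ep)$ a ball for a metric of weak convergence.

\begin{prop}[Screening]\label{prop:screen}
Let $\Gc(P)<\infty$. For every integer $L\ge1$ there is a law $\tilde P$ on neutral configurations in $\sq_{L+6}$, with a finite mean number of points and with restriction $P_L$ to $\sq_L$, which has the following property. Place $k$ independent copies of $\tilde P$ at the centers of disjoint translates of $\sq_{L+30}$, and let $\hat P$ be the law of their union. If the square $U$ contains the corresponding translates of $\sq_{L+6}$, then
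\[
\Ent(\hat P|Q_U)\le k\big(L^2\Gc(P)+C_PL\big)+\alpha\big(|U|-kL^2\big).
\]
In particular, $\Ent(\tilde P|Q_{L+6})\le L^2\Gc(P)+C_P'L$.
\end{prop}

\begin{prop}\label{prop:LB}
In the setting of Theorem \ref{th:local}, for every stationary $P$ and every $\ep>0$,
\[
\liminf_{N\to\infty}\ell_N^{-2}\log\PN\big(P_{B_N}\in\mathcal B(P,\ep)\big)\ge-\Gc(P).
\]
\end{prop}

\begin{prop}\label{prop:UB}
In the setting of Theorem \ref{th:local}, for every stationary $P$ and every $R\ge1$,
\[
\lim_{\ep\to0}\limsup_{N\to\infty}\ell_N^{-2}\log\PN\big(P_{B_N}\in\mathcal B(P,\ep)\big)\le-\Gc_R(P).
\]
\end{prop}

\begin{prop}\label{prop:liminf}
For every stationary $P$, $\liminf_{R\to\infty}\Gc_R(P)\ge\Gc(P)$.
\end{prop}

Propositions \ref{prop:LB} and \ref{prop:UB} imply $\Gc_R\le\Gc$. With Proposition \ref{prop:liminf} we obtain
\begin{equation}\label{sup}
\Gc=\lim_{R\to\infty}\Gc_R=\sup_{R\ge1}\Gc_R .
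\end{equation}
Restriction to an open square is continuous, so each $\Gc_R$ is lower semi-continuous. Hence so is $\Gc$.

\subsection{Proof of Theorem \ref{th:main}(1)}
The upper bound in \eqref{sandwich} gives $\Ent(P_R|(P_\beta)_R)\ge\Ent(P_R|Q_R^c)-CR$. By \eqref{sup}, the lower limit of $R^{-2}\Ent(P_R|(P_\beta)_R)$ is at least $\Gc(P)$. Conversely, let $\Gc(P)<\infty$ and $L=\lceil R\rceil$. The lower bound in \eqref{sandwich} gives
\[
\Ent(P_R|(P_\beta)_R)\le\Ent(\tilde P|(P_\beta)_{L+6})\le\Ent(\tilde P|Q_{L+6})+CL\le L^2\Gc(P)+O(L).
\]
So $\ent[P|P_\beta]$ exists and equals $\Gc(P)$. In particular $\Gc\ge0$ and $\Gc(P_\beta)=0$. \qed

\subsection{Proof of Theorem \ref{th:main}(2)}
It remains to show that $\Gc(P)=0$ implies $P=P_\beta$. Fix $\psi$ and an integer $R$ with $\supp\psi\subset\sq_R$. Let $L$ be a multiple of $R$, and tile $\sq_L$ by $m=(L/R)^2$ translates of $\sq_R$. Let $\psi_1,\dots,\psi_m$ be the corresponding translates of $\psi$, and write $Q:=Q_{L+6}$. By Proposition \ref{prop:screen}, $\Ent(\tilde P|Q)=O(L)=o(m)$.

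\emph{Step 1: an upper bound.} Expanding the product and using \eqref{product}, we have for $t>0$
\[
\Esp_Q\prod_j\big(1+te^{\Cf(\psi_j)}\big)\le\big(1+t\Lc_R^c(\psi)\big)^m .
\]
Apply \eqref{entineq} to $\tilde P$ and $Q$, divide by $m$ and let $L\to\infty$. This gives $\Esp_P\log(1+te^{\Cf(\psi)})\le t\Lc_R^c(\psi)$. Divide by $t$, let $t\to0$ using Fatou's lemma, and then let $R\to\infty$. We obtain
\begin{equation}\label{up}
\Esp_Pe^{\Cf(\psi)}\le\Lc(\psi).
\end{equation}

\emph{Step 2: a lower bound.} Put $F_j:=\cosh\Cf(\psi_j)$ and $\gamma_j:=1-tF_j+t^2F_j^2\ge e^{-tF_j}$. By Corollary \ref{cor:Gin}(2),
\[
\Esp_Q[\gamma_1\cdots\gamma_{j-1}F_j]\ge\Lc_R(\psi)\,\Esp_Q[\gamma_1\cdots\gamma_{j-1}].
\]
In the representation \eqref{SG1}, $F_j$ becomes $\re Y_{\psi_j}$ and $F_j^2$ becomes $\frac12(1+\re Y_{2\psi_j})$. Products over different squares become products. These variables are bounded, so the image of each $\gamma_j$ is nonnegative when $t\le t_0(\psi)$. Consequently
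\[
\Esp_Q[\gamma_1\cdots\gamma_{j-1}F_j^2]\le|Y_{2\psi}|\,\Esp_Q[\gamma_1\cdots\gamma_{j-1}].
\]
By induction, $\Esp_Qe^{-t\sum_jF_j}\le(1-t\Lc_R(\psi)+t^2|Y_{2\psi}|)^m$. As in Step 1, \eqref{entineq} yields $\Esp_P\cosh\Cf(\psi)\ge\Lc_R(\psi)-t|Y_{2\psi}|$. Therefore
\begin{equation}\label{down}
\Esp_P\cosh\Cf(\psi)\ge\Lc(\psi).
\end{equation}

Since $\Lc$ is even, \eqref{up} for $\pm\psi$ and \eqref{down} force equality in \eqref{up}. The law $P$ has finite entropy, so it is carried by simple configurations. Thus $P=P_\beta$. \qed

\subsection{Proof of Theorems \ref{th:main}(3) and \ref{th:Z}}
By \eqref{coercive} and \eqref{sup}, $\Gc\ge c\,\ent-C$. Hence, for every $\bar P\in\Pone$, including when $\int\ent[\bar P^x]dx=\infty$,
\[
\bF(\bar P)=\int_\Lambda\Gc(\bar P^x)\,dx+2\log z+\hb .
\]
So $\min\bF=2\log z+\beta/2$, and the minimum is attained only if $\bar P^x=P_\beta$ for a.e.\ $x$.

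The $\Gc_R$ are uniformly bounded below. By \eqref{sup} and Fatou's lemma, $\int\Gc(\bar P^x)dx=\sup_R\int\Gc_R(\bar P^x)dx$. Each of these integrals is lower semi-continuous in $\bar P$, since $\int\Ent(\bar P_R^x|Q_R^c)dx=\Ent(\bar P_R|dx\otimes Q_R^c)$. Hence $\bF=\bF^{\rm sc}$, and Proposition \ref{prop:LSZ} gives the LDP. Theorem \ref{th:Z} is now Proposition \ref{prop:Z}. \qed

\subsection{Proof of Theorem \ref{th:local}}
Bounded continuous functions that depend on a bounded region determine the weak topology. Replacing $\Cf_N$ by its restriction to $B_N$ changes the integral of such a function against $P_{B_N}$ by $O(1/\ell_N)$, uniformly in the configuration. We may therefore make this replacement, here and in the next two sections.

Similarly, $P_{B_N}$ is invariant under any fixed translation up to an error $O(1/\ell_N)$. So it eventually avoids a neighborhood of each non-stationary law. Propositions \ref{prop:LB} and \ref{prop:UB} and \eqref{sup} then give a weak LDP with rate function $\Gc$.

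On the event $E_\tau$ of Lemma \ref{lem:comp}, the mean number of points in $\sq_R$ under $P_{B_N}$ is at most $\tau R^2$ for every $R$. This defines a relatively compact set of laws. Hence the sequence is exponentially tight, and the full LDP holds with a good rate function \cite[Lemma 1.2.18]{DZ}. \qed

\section{Large deviations: lower bound}\label{sec:LB}

\subsection{Screening by random thinning}
We prove Proposition \ref{prop:screen}. Let $(\Cf,X)$ be given by Lemma \ref{lem:LSZ}(1). The radii $r(p)$ are always computed in $\Cf$, and constants may depend on $P$.

\emph{Step 1: thinning.} Let $\chi:\R^2\to[0,1]$ be smooth, equal to $1$ on $\sq_L$ and supported in $\sq_{L+2}$, with $|\nabla\chi|\le C$. Keep each point $p$ independently with probability $\chi(p)$, and let $\sigma_p$ be the indicator that it is kept. Put $\mu:=\sum_p\sigma_pq_p\delta_p^{(r(p))}$. The charge that the field $\chi X$ does not account for is
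\begin{equation}\label{nu}
\nu:=\mu+\frac{\dv(\chi X)}{2\pi}=\sum_p(\sigma_p-\chi(p))q_p\delta_p^{(r(p))}+\sum_p(\chi(p)-\chi)q_p\delta_p^{(r(p))}+\frac{\nabla\chi\cdot X}{2\pi}.
\end{equation}
It is supported in $\overline{\sq_{L+4}}\setminus\sq_{L-2}$, and its total mass is the integer $\mu(\R^2)$.

Tile $\sq_{L+6}\setminus\sq_{L+4}$ by unit squares $K_1,\dots,K_m$ in cyclic order, so that $m=O(L)$. Let $O_l$ and $O_l'$ be the disks of radii $10$ and $9$ concentric with $K_l$. Choose smooth functions $\zeta_l$ supported in $O'_l$, uniformly bounded in $C^1$, whose sum is $1$ near $\overline{\sq_{L+4}}\setminus\sq_{L-2}$. We claim that, in the norm of $H^{-1}(\R^2)$,
\begin{equation}\label{Hm1}
\Esp\|\zeta_l\nu\|^2_{H^{-1}}\le C .
\end{equation}

For $r\le1$ we have $\|g\,\delta_p^{(r)}\|^2_{H^{-1}}\le C\|g\|_\infty^2(1+|\log r|)$. Let $S_l$ be the sum of $1+|\log r(p)|$ over the points of $O_l$. By \eqref{coercive}, $\Esp S_l\le C$. Given $(\Cf,X)$, the terms of the first sum in \eqref{nu} are independent and centered, so this sum contributes at most $C\Esp S_l$. In the second sum, $|\chi(p)-\chi|\le Cr(p)$ on the circle around $p$. Its contribution to the squared norm is therefore at most
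\[
C\Big(\sum_{p\in O_l}r(p)\sqrt{1+|\log r(p)|}\Big)^2\le CS_l\sum_{p\in O_l}r(p)^2\le CS_l ,
\]
because the disks are disjoint. The last term of \eqref{nu} is controlled by $\int_{O_l}|X|^2$. This proves \eqref{Hm1}.

\emph{Step 2: neutralizing.} We round the fluxes to integers as in \cite[Section 5.2]{LSZ}. Let
\[
c_l:=\nu(\zeta_l),\qquad s_l:=c_1+\dots+c_l,\qquad s_0:=0,\qquad n_l:=\lfloor s_l\rfloor-\lfloor s_{l-1}\rfloor .
\]
Then $\sum_ln_l=s_m=\mu(\R^2)$, and $\Esp n_l^2\le C$ by \eqref{Hm1}. Add $|n_l|$ independent uniform points to $K_l$, with sign opposite to that of $n_l$. The kept points and the added points form a neutral configuration. Its law is $\tilde P$, and its mean number of points is $n(P)L^2+O(L)$.

\emph{Step 3: energy.} We have
\[
\nu-\sum_ln_l\one_{K_l}=\sum_l\big(\zeta_l\nu-c_l\one_{K_l}\big)+\sum_{l<m}(s_l-\lfloor s_l\rfloor)\big(\one_{K_l}-\one_{K_{l+1}}\big).
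\]
Each summand has total mass $0$ and is supported in $O_l'$. By the Poincar\'e inequality on $O_l$ and the Riesz representation theorem, it is the divergence of a field which vanishes outside $O_l$ and whose $L^2$ norm is at most $C$ times the $H^{-1}$ norm of the summand. The disks $O_l$ have bounded overlap. So there is a field $X'$, supported in $\bigcup_l O_l\subset\sq_{L+30}$, such that
\[
-\dv(\chi X+X')=2\pi\Big(\mu-\sum_ln_l\one_{K_l}\Big),\qquad\Esp\int|X'|^2=O(L).
\]
The set $\bigcup_lO_l$ has area $O(L)$, so $\Esp\int|\chi X+X'|^2\le L^2\Wo(P)+O(L)$.

The disks of the kept points do not meet the $K_l$. By Newton's theorem, the mean of $w$ over the positions of the added points is
\[
D\Big(\mu-\sum_ln_l\one_{K_l}\Big)+\sum_p\sigma_p\log r(p)+O\Big(\sum_l|n_l|\Big).
\]
The last term accounts for the absent self-interactions. The middle term is at most $\sum_{p\in\sq_L}\log r(p)$. The same formula holds for the union of $k$ copies, whose fields have disjoint supports. By \eqref{thomson},
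\[
\Esp_{\hat P}\,w\le k\Big(L^2\Big(\frac1{2\pi}\Wo(P)-\Ws(P)\Big)+O(L)\Big).
\]

\emph{Step 4: entropy.} Thinning is a Markov kernel. It sends $\Pi_{L+4}$ to a Poisson law whose density with respect to $\Pi_{L+4}$ is at most $e^{O(L)}$. So the kept points have entropy at most $L^2\ent[P]+O(L)$ relative to $\Pi_{L+4}$. Given $(n_l)_l$, the added points have entropy $\sum_l(2+\log|n_l|!)$ relative to the Poisson law on the ring, and this has mean $O(L)$. By the chain rule and convexity,
\[
\Ent(\tilde P|\Pi_{L+6})\le L^2\ent[P]+O(L).
\]
Finally,
\[
\Ent(\hat P|Q_U)=k\big(\Ent(\tilde P|\Pi_{L+6})-2(L+6)^2\big)+\hb\Esp_{\hat P}\,w-\Esp_{\hat P}|\Cf|\log z+\log\Xi_U .
\]
Since $\log\Xi_U\le\alpha|U|$ and $\alpha=2-\beta/2$, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:LB}}
We may assume $\Gc(P)<\infty$. Write $B=B_N$ and $\ell=\ell_N$. Fix $L$, and apply Proposition \ref{prop:screen} with $U=B$ and $k=\lfloor\ell/(L+30)\rfloor^2$. This gives
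\[
\Ent(\hat P|Q_B)\le\ell^2\big(\Gc(P)+O(1/L)+o(1)\big).
\]
Let $F$ be a bounded function that depends on a bounded region. By the law of large numbers for the $k$ copies, $|\int F\,dP_B-\int F\,dP|\le C_F/L$ with $\hat P$-probability tending to $1$. Likewise $\hat P(E_\tau)\to1$ for $\tau$ large. So, for $L$ large, the event $E:=E_\tau\cap\{P_B\in\mathcal B(P,\ep)\}$ satisfies $\hat P(E)\to1$. By \eqref{entineq},
\[
\log Q_B(E)\ge-\frac{\Ent(\hat P|Q_B)+\log2}{\hat P(E)} .
\]
Lemma \ref{lem:comp} transfers this bound to $\PN$. Let $L\to\infty$. \qed

\section{Large deviations: upper bound}\label{sec:UB}

\subsection{Proof of Proposition \ref{prop:UB}}
Let $F$ be a bounded continuous function of the configuration in $\sq_R$, and let $k:=\lfloor\ell/R\rfloor-1$. For $y\in[0,R)^2$, let $B^y\subset B$ be the square of side $kR$ whose lower left corner is that of $B$ shifted by $y$. Tile it by $k^2$ squares of side $R$, and let $S_y$ be the sum of $F(\theta_c\Cf_N)$ over their centers $c$. Then
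\[
\frac{\ell^2}{R^2}\int F\,dP_B=\frac1{R^2}\int_{[0,R)^2}S_y\,dy+O(\ell).
\]
Apply Lemma \ref{lem:comp} to $B^y$, with $2\tau$ in place of $\tau$. The error is uniform in $y$, because the lemma holds for every sequence of squares. The second inequality in \eqref{onsager} decouples the tiles, and gives
\[
\Esp\big[\one_{E_\tau}e^{S_y}\big]\le e^{o(\ell^2)}\big(e^{-\alpha R^2}\,\Xi_R^c\,\Esp_{Q_R^c}e^F\big)^{k^2}.
\]
By Jensen's inequality in $y$ and Markov's inequality,
\begin{multline*}
\lim_{\ep\to0}\limsup_{N\to\infty}\ell^{-2}\log\PN\big(E_\tau\cap\{P_B\in\mathcal B(P,\ep)\}\big)\\
\le-R^{-2}\big(\Esp_PF-\log\Esp_{Q_R^c}e^F-\log\Xi_R^c+\alpha R^2\big).
\end{multline*}
Optimize over $F$, and let $\tau\to\infty$ using the first claim of Lemma \ref{lem:comp}. \qed

\subsection{Proof of Proposition \ref{prop:liminf}}
If $\ent[P]=+\infty$, the claim follows from \eqref{coercive}. Otherwise, with $B=\sq_R$,
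\[
\Gc_R(P)=R^{-2}\Ent(P_R|\Pi_R)+\hb R^{-2}\,\Esp_P\,w_B(\Cf_B)-n(P)\log z-\hb .
\]
So we must show that
\begin{equation}\label{goal}
\liminf_{R\to\infty}R^{-2}\,\Esp_P\,w_B(\Cf_B)\ge\frac1{2\pi}\Wo(P)-\Ws(P).
\end{equation}

Let $V\in H_0^1(B)$ solve $-\Delta V=2\pi\sum_{p\in B}q_p\delta_p^{(r_B(p))}$, where $r_B$ is computed in $\Cf_B$. By \eqref{newton},
\[
w_B(\Cf_B)=\frac1{2\pi}\int_B|\nabla V|^2-\sum_{p\in B}|\log r_B(p)| .
\]
We have $|\log r_B(p)|\le|\log r(p)|+\log_+(1/d_B(p))$, with $r$ computed in $\Cf$. So the last sum has mean at most $R^2\Ws(P)+O(R)$.

For the integral we use image charges. Extend $\Cf_B$ to a $2R$-periodic configuration by repeated reflections in the sides of $B$, reversing the signs at each reflection. In the extended configuration, the radius $r$ of a point $p\in B$ is exactly $r_B(p)$. The gradient of the odd extension of $V$ is therefore admissible in the definition of $\Wo$. Let $P^{(R)}$ be the law of the extended configuration, translated by a uniform vector of a period cell. It is stationary and simple, and
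\[
\Wo(P^{(R)})\le R^{-2}\,\Esp_P\int_B|\nabla V|^2 .
\]
A fixed window meets a mirror line with probability $O(1/R)$. Hence $P^{(R)}$ converges to the average of the four images of $P$ under the group generated by the sign-reversing reflections in the two axes. The functional $\Wo$ is affine and invariant under this group, so it takes the value $\Wo(P)$ at the limit. Lemma \ref{lem:LSZ}(2) gives $\liminf\Wo(P^{(R)})\ge\Wo(P)$, and \eqref{goal} follows. \qed

\begin{thebibliography}{MMP78}

\bibitem[AS21]{AS} S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49 (2021).

\bibitem[BW24]{BW} R. Bauerschmidt and C. Webb. The Coleman correspondence at the free fermion point. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem[BL26]{BL} J. Boursier and T. Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.

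\bibitem[BS25]{BS} J. Boursier and S. Serfaty. Multipole and Berezinskii--Kosterlitz--Thouless transitions in the two-component plasma. arXiv:2509.09449.

\bibitem[BFL77]{BFL} J. Bricmont, J.-R. Fontaine and L. J. Landau. On the uniqueness of the equilibrium state for plane rotators. \emph{Comm. Math. Phys.} 56 (1977).

\bibitem[DZ98]{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.

\bibitem[Fr\"o76]{Fro} J. Fr\"ohlich. Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems. \emph{Comm. Math. Phys.} 47 (1976).

\bibitem[FP78]{FP} J. Fr\"ohlich and Y. M. Park. Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. \emph{Comm. Math. Phys.} 59 (1978).

\bibitem[Geo94]{Geo} H.-O. Georgii. Large deviations and the equivalence of ensembles for Gibbsian particle systems with superstable interaction. \emph{Probab. Theory Related Fields} 99 (1994).

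\bibitem[Gie86]{Gie} R. Gielerak. On the DLR equation for the two-dimensional sine-Gordon model. \emph{J. Math. Phys.} 27 (1986).

\bibitem[Gin70]{Gin} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16 (1970).

\bibitem[GP77]{GP} J. Gunson and L. S. Panta. Two-dimensional neutral Coulomb gas. \emph{Comm. Math. Phys.} 52 (1977).

\bibitem[JSW20]{JSW} J. Junnila, E. Saksman and C. Webb. Imaginary multiplicative chaos: moments, regularity and connections to the Ising model. \emph{Ann. Appl. Probab.} 30 (2020).

\bibitem[LRV15]{LRV} H. Lacoin, R. Rhodes and V. Vargas. Complex Gaussian multiplicative chaos. \emph{Comm. Math. Phys.} 337 (2015).

\bibitem[Leb17]{Leb} T. Lebl\'e. Local microscopic behavior for 2D Coulomb gases. \emph{Probab. Theory Related Fields} 169 (2017).

\bibitem[LS17]{LS} T. Lebl\'e and S. Serfaty. Large deviation principle for empirical fields of Log and Riesz gases. \emph{Invent. Math.} 210 (2017).

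\bibitem[LSZ17]{LSZ} T. Lebl\'e, S. Serfaty and O. Zeitouni, with an appendix by W. Wu. Large deviations for the two-dimensional two-component plasma. \emph{Comm. Math. Phys.} 350 (2017). arXiv:1510.01955.

\bibitem[Leb77]{Lebo} J. L. Lebowitz. Coexistence of phases in Ising ferromagnets. \emph{J. Stat. Phys.} 16 (1977).

\bibitem[MMP78]{MMP} A. Messager, S. Miracle-Sol\'e and C.-E. Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.} 58 (1978).

\bibitem[She07]{She} S. Sheffield. Gaussian free fields for mathematicians. \emph{Probab. Theory Related Fields} 139 (2007).

\end{thebibliography}

\end{document}
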